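\documentclass{article}
\usepackage{natbib}
\bibpunct[ ]{(}{)}{,}{a}{}{,}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Le}{\mathcal L_{\varepsilon}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}

\title{The lower tail rate function of the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large deviations of the directed landscape occur at two speeds. The rate function for the upper tail was found by \cite{DDV}, and \cite{Spivak} used it to compute the tails of the geodesic. We find the rate function for the lower tail, at the level of the metric. It is the integral of a local cost, which is the least Mabuchi energy of a convex function on a half-plane lying above a given cone. This determines the joint lower tail of any finite collection of distances. The proof rests on an exact formula for the joint law of the weights of optimal disjoint cycles in exponential last passage percolation on a torus.
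\end{abstract}

\section{Introduction}

The directed landscape $\mathcal L$ of \cite{DOV} is a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ that satisfies the reverse triangle inequality. As $\e\to0$,
$$\Le(x,s;y,t):=\e\mathcal L(\e^{-1/2}x,s;\e^{-1/2}y,t)\ \longrightarrow\ d(x,s;y,t):=-\frac{(y-x)^2}{t-s}.$$
\cite*{DDV} computed the cost of making $\Le$ larger than $d$, which is of order $\e^{-3/2}$. They predicted a second theory, at speed $\e^{-3}$, for making it smaller. Our main result gives the rate function of this second theory.

Call $L:\R\to\R$ a \emph{profile} if it is convex, $L(v)\ge v^2$, and $L(v)=v^2$ for large $|v|$. On the half-plane $\{(j,\rho):\rho>0\}$ let
$$u_0(j,\rho)=\frac{j^2}{\rho}+\frac{\rho^2}{2}.$$
A \emph{test function} is a function $u=u_0+\rho\,k(j/\rho,\rho)$ with positive definite Hessian, where $k$ is smooth and compactly supported on $\R\times[0,\infty)$. Define
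\begin{equation}\label{phi}
\begin{aligned}
\cM(u)&=\iint\log\frac{\det\nabla^2u_0}{\det\nabla^2u}\,dj\,d\rho,\\
\Phi(L)&=\inf\big\{\cM(u):\ u\text{ a test function},\ u(j,\rho)\ge\rho L(j/\rho)\big\}.
\end{aligned}
\end{equation}
A \emph{Lagrangian} is a continuous function $L(z,v)$ on $\R^2\times\R$ which is a profile for each $z$ and equals $v^2$ outside a compact set. Its metric and its rate are
$$e_L(x,s;y,t)=\sup_\gamma\Big(-\int_s^tL\big((\gamma(\tau),\tau),\gamma'(\tau)\big)\,d\tau\Big),\qquad I(L)=\int_{\R^2}\Phi(L(z,\cdot))\,dz,$$
where $\gamma$ ranges over absolutely continuous paths with $\gamma(s)=x$ and $\gamma(t)=y$.

\begin{thm}\label{metricthm}
Let $L$ be a Lagrangian, and let $U=\R^4_\uparrow\cap[-n,n]^4$ with $n$ sufficiently large. Then
$$\lim_{\eta\downarrow0}\limsup_{\e\to0}\Big|\e^3\log P(\Le\le e_L+\eta\text{ on }U)+I(L)\Big|=0.$$
\end{thm}

These metrics account for all finite-dimensional lower tails.

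\begin{thm}\label{pointthm}
For any $(p_1;q_1),\dots,(p_n;q_n)\in\R^4_\uparrow$ and $\alpha_1,\dots,\alpha_n\in\R$,
$$\lim_{\e\to0}\e^3\log P\big(\Le(p_i;q_i)\le\alpha_i\ \forall i\big)=-\inf\big\{I(L):e_L(p_i;q_i)\le\alpha_i\ \forall i\big\}.$$
\end{thm}

One should think of $-u(j,\rho)$ as the length per unit area of the best system of disjoint paths with density $\rho$ and current $j$. The metric sees only the tangent cone of $u$ at the origin, but the cost depends on all of $u$. The functional $\cM$ is the Mabuchi energy of toric K\"ahler geometry, in the form given by \cite{Don02}. Its Euler--Lagrange equation is the equation of \cite{Abreu} for zero scalar curvature.

Large deviations of the landscape have so far been understood mainly in the upper tail. There the explicit rate function of \cite{DDV} turns tail questions into optimization problems, such as the one that \cite{Spivak} solved for the geodesic. In the lower tail, one-point rates are classical; see \cite{DZ}, \cite{Joh} and \cite{RRV}. For a single height function, \cite{DA} computed the cost of slow growth on a ring, \cite{OT} proved upper and lower bounds for TASEP, and \cite{dGKW} found the surface tension of the related five-vertex model. At the level of the metric, \cite{Verges}, following \cite{BGS}, showed that the corresponding rate in first passage percolation is the integral of a local cost. That cost comes from subadditivity and is not identified. Our passage from local to global costs follows the same general plan, and the new content is the formula \eqref{phi}. We treat one-sided events only, and do not discuss two-sided neighborhoods of a metric.

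The formula comes from an exact computation on a torus. Put independent exponential weights of mean $1$ on the sites of $(\Z/N\Z)^2$, where $N\ge3$. A \emph{family} is a possibly empty collection of vertex-disjoint cycles with steps $(1,0)$ and $(0,1)$. It has \emph{class} $(a,b)$ if it uses $Na$ horizontal and $Nb$ vertical steps. The classes are the lattice points of the triangle $a,b\ge0$, $a+b\le N$, and $g=\binom{N-1}2$ of them are interior. Let $F(a,b)$ be the largest weight of a family of class $(a,b)$. For an interior class, let $A_{ab}$ be the area of the polygon
\begin{equation}\label{cell}
\big\{\xi\in\R^2:\ F(a,b)+\xi\cdot(a,b)\ge F(a',b')+\xi\cdot(a',b')\text{ for all }(a',b')\big\}.
\end{equation}
Let $\mathsf r,\mathsf c\in\R^N$ be the row and column sums and $S$ the total weight, and put $m=S-\max_{a+b=N-1}F(a,b)$.

\begin{thm}\label{torusthm}
The vector $(\mathsf r,\mathsf c,A)$ almost surely determines $F$, and hence $m$. Its density with respect to Lebesgue measure on $\{\sum\mathsf r_i=\sum\mathsf c_i\}\times(0,\infty)^g$ is proportional to $e^{-S}m_+^{N-1}$.
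\end{thm}

Thus, up to a boundary factor, the Monge--Amp\`ere masses of $F$ are uniformly distributed. This is the source of the $\log\det$ in \eqref{phi}. We obtain Theorem \ref{torusthm} as a zero temperature limit of the spectral theory of dimers of \cite{KO} and \cite{GK}. Tropical spectral curves have been used for other purposes by \cite{IT} and \cite{BB}, and large deviations of another random concave function on a triangle were studied by \cite{NS}.

\section{Solution of a periodic problem}

We first consider a version of our question with no boundary and no scaling limit.

\begin{prob}\label{periodic}
Let $\ell:[0,\infty)^2\to\R$ be continuous, concave and homogeneous of degree one. Find the rate of decay of the probability that every cycle on the torus has weight at most $\ell$ of its displacement.
\end{prob}

Let $\Sigma=\{a,b>0,\ a+b<1\}$, and let $f_N$ be the least concave function on $\bar\Sigma$ with $f_N(a/N,b/N)\ge N^{-2}F(a,b)$ for all classes. Since $\ell$ is superadditive, the event in Problem \ref{periodic} is $\{f_N\le\ell\}$. The pair $(S/N^2,f_N)$ belongs to
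$$\cC=\{(s,f):\ s\ge0,\ f\text{ concave on }\Sigma,\ s(a+b)\le f\le s\}.$$
We use locally uniform convergence for $f$, so the sets $\{s\le s_0\}$ are compact. Put
$$f_*=\Big(\sqrt{a(1-b)}+\sqrt{b(1-a)}\Big)^2,\qquad\cR(s,f)=s-1-\int_\Sigma\log\frac{\det\nabla^2f}{\det\nabla^2f_*}.$$
Inside a determinant, $\nabla^2f$ always means the absolutely continuous part of the Hessian.

\begin{pro}\label{torusprop}
As $N\to\infty$, $f_N\to f_*$ in probability, and
$$N^{-2}\log P(f_N\le\ell)\to-\inf\{\cR(s,f):(s,f)\in\cC,\ f\le\ell\}.$$
The infimum does not change if we also require $f\le f_*$.
\end{pro}

We will prove Theorem \ref{torusthm}, use it to estimate volumes, and then check that $f_*$ is the typical shape.

\medskip
We start with the dimer model. Take a white and a black copy of every site. Join the white copy of $i$ to the black copies of $i$, $i+(1,0)$ and $i+(0,1)$ by edges of types $0$, $1$ and $2$. This is the honeycomb graph on the torus. Its perfect matchings correspond to families, with the edges of type $0$ marking unvisited sites.

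Let $W$ be the space of real functions $\theta$ on the edges modulo gauge, that is, modulo adding a constant to the three edges at a vertex. The edges of any two types form $N$ cycles, called zigzags. Let $\zeta(\theta)\in\R^{3N}$ list the alternating sums of $\theta$ along the zigzags. These satisfy one linear relation, and the fibers $W_\zeta$ are parallel affine spaces of dimension $2g$.

The \emph{spectral curve} of $\theta$ is the zero set of the Kasteleyn determinant $\sum\pm Z_{ab}x^ay^b$, where $Z_{ab}$ is the sum of $\exp\sum\theta$ over the matchings of class $(a,b)$. Its \emph{amoeba} is its image under $(\log|x|,\log|y|)$. The bounded components of the complement of the amoeba are called \emph{holes}, and are labeled by interior classes. Let $W_\zeta^\circ\subset W_\zeta$ be the set where the curve is smooth.

We use the following known result. Parts (a) and (b) are due to \cite{KOS} and \citet[Sections 3 and 4]{KO}. The symplectic form in (c) is that of \cite{GK}, and its identification is due to \cite{GI}.

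\begin{thm}\label{spectral}
For generic $\zeta$, the set $W_\zeta^\circ$ has full measure in $W_\zeta$, and the following hold.
\begin{enumerate}
\item[(a)] The spectral curves of $W_\zeta^\circ$ are the smooth Harnack curves of degree $N$ whose intersections with the three coordinate lines are prescribed by $\zeta$. Each has $g$ compact ovals, which map homeomorphically onto the boundaries of the holes. The areas of the holes give a diffeomorphism from this set of curves onto $(0,\infty)^g$.
\item[(b)] The spectral transform is a smooth bijection from $W_\zeta^\circ$ onto the set of these curves with one marked point $(x_i,y_i)$ on each compact oval.
\item[(c)] It pulls $\sum_id\log|x_i|\wedge d\log|y_i|$ back to a translation invariant symplectic form that does not depend on $\zeta$.
\end{enumerate}
\end{thm}

Since (c) is central here, we add a short derivation. The linear functions on $W$ are the flows $J$, meaning functions on edges with zero sum at each vertex. At a vertex with edges $e_0,e_1,e_2$, put $[J,J']=J(e_1)J'(e_2)-J(e_2)J'(e_1)$. Half the sum of $[J,J']$ over all vertices is the intersection number on the torus. Counting the black vertices with a minus sign gives instead the Goncharov--Kenyon bracket $\{J,J'\}$, which is constant and vanishes on zigzags.

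The marked points are the Floquet multipliers for which the Kasteleyn operator $\mathsf K$ has a null vector $\psi_i$ vanishing at a fixed black vertex. These zeros are simple. There is a two-dimensional space of vectors $\phi_i$, with the inverse multiplier, such that $\phi_i\mathsf K$ vanishes at all other black vertices. The function $J_{il}(wb)=\phi_i(w)\mathsf K(w,b)\psi_l(b)$ then has zero sum at every vertex. Differentiating $\mathsf K\psi_i=0$ gives $J_{ii}=-h_1\,d\log x_i-h_2\,d\log y_i$, where $h$ is the homology class of $J_{ii}$. Every $h$ occurs, because the curve is smooth and the zero is simple.

By inspection, $[J_{ii},J_{ll}]$ equals $[J_{li},J_{il}]$ at white vertices and $-[J_{li},J_{il}]$ at black ones. So $\{J_{ii},J_{ll}\}$ is the intersection number of $J_{li}$ and $J_{il}$. For $i\ne l$ these have nontrivial multipliers, so they are boundaries and the number is $0$. For $i=l$, two choices of $\phi_i$ give $\{\log x_i,\log y_i\}=\pm1$, with a sign independent of $i$. This is (c).

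\medskip
For $\theta\in W$, let $F(a,b)$ be the maximum of $\sum\theta$ over matchings of class $(a,b)$. It is defined up to a common additive constant, so \eqref{cell} defines areas $A(\theta)$.

\begin{lem}\label{tropical}
There is $c_N>0$ such that, for every $\zeta$, the map $A$ sends Lebesgue measure on $W_\zeta$ to $c_N$ times Lebesgue measure on $(0,\infty)^g$.
\end{lem}

\begin{proof}
We first prove this for generic $\zeta$ and the areas $\tilde A(\theta)$ of the holes. Let $\Omega_i=d\log|x_i|\wedge d\log|y_i|$. By (b) and (c), the spectral transform is a diffeomorphism that carries Lebesgue measure to a fixed multiple of $\Omega_1\wedge\dots\wedge\Omega_g$. The form $\Omega_i$ involves only the curve and the $i$th marked point, and its integral over the $i$th oval is $\pm d\tilde A_i$. Integrating over all the ovals and using (a) gives the claim.

Next we show that $|\tilde A(\theta)-A(\theta)|\le C(1+|\theta|)$, with constants depending on $N$. We have $\log Z_{ab}=F(a,b)+O(1)$. So at distance more than $C$ from the boundaries of the polygons \eqref{cell}, one monomial exceeds the sum of the others, and the point lies in the complementary component with the label of that monomial. The Ronkin function is within $O(1)$ of $\max(F(a,b)+\xi\cdot(a,b))$, and on a hole its gradient is an interior class. Hence all holes, like all interior polygons, lie within $C(1+|\theta|)$ of the origin. The estimate follows.

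Suppose $\zeta(\theta)=0$ and $A(\theta)=0$. Then $F$ is constant on the boundary classes and its concave hull has no interior vertex, so the hull is constant. The three matchings that use a single type of edge are therefore all of maximal weight. They cover every edge, so linear programming duality shows that $\theta=0$ in $W$. By continuity and homogeneity, $|A(\theta)|+|\zeta(\theta)|^2\ge c|\theta|^2$ on $W$.

Finally let $\beta\to\infty$, and choose $\zeta_\beta\to\zeta$ with $\beta\zeta_\beta$ generic. For continuous compactly supported $\varphi$, the first step gives
$$\int_{W_{\zeta_\beta}}\varphi\big(\beta^{-2}\tilde A(\beta\theta)\big)\,d\theta=c_N\int_{(0,\infty)^g}\varphi.$$
By the two estimates, the integrands have uniformly bounded support and converge uniformly to $\varphi(A(\theta))$.
\end{proof}

We will use standard facts about the Monge--Amp\`ere measure $\mu_f$ of a concave function; see \citet[Chapter 2]{Figalli}. It depends continuously on $f$, its absolutely continuous part is $\det\nabla^2f$, and $\mu_{f+f'}\ge\mu_f+\mu_{f'}$. If $\mu_f\le\mu_{f'}$ and $f\le f'$ on $\partial\Sigma$, then $f\le f'$. Every finite measure $\mu$ on $\Sigma$ is the measure of a unique concave function $\phi[\mu]$ vanishing on $\partial\Sigma$, and $\phi[\mu]$ converges uniformly when $\mu$ converges weakly. In our case
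$$\mu_{f_N}=N^{-2}\sum A_{ab}\,\delta_{(a,b)/N}.$$

\begin{proof}[Proof of Theorem \ref{torusthm}]
Given real site weights $\omega$, put $\theta=-\omega$ on the edges of type $0$ and $\theta=0$ elsewhere. The weight of a matching is then the weight of its family minus $S$. Up to sign, the zigzag sums are $\mathsf r$, $\mathsf c$ and $N$ zeros. The kernel of $\omega\mapsto\theta\in W$ consists of the functions that are constant on each antidiagonal and have zero sum. By counting dimensions, the image is the union of all fibers whose last $N$ zigzag sums vanish. So by Lemma \ref{tropical}, Lebesgue measure modulo the kernel is sent to a multiple of $d\mathsf r\,d\mathsf c\,dA$.

The value $F(a,0)$ is the sum of the $a$ largest row sums, and similarly for $F(0,b)$, while $F=S$ when $a+b=N$. If all $A_{ab}$ are positive then $F$ agrees with its concave hull, and so it is determined by $(\mathsf r,\mathsf c,A)$ by comparison.

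It remains to integrate $e^{-S}1\{\omega\ge0\}$ over the kernel. The result is a multiple of $e^{-S}(\sum_tm_t)_+^{N-1}$, where $m_t$ is the smallest weight on the $t$th antidiagonal. A family with $a+b=N-1$ misses exactly one site on each antidiagonal. Any such choice of sites can occur, because a zigzag with one vertex of each color removed has a perfect matching. Hence $\sum_tm_t=m$.
\end{proof}

Let $\nu_N=e^{-S}m_+^{N-1}d\mathsf r\,d\mathsf c\,dA$, and put $\mathcal J(s,f)=-s+\int_\Sigma(1+\log\det\nabla^2f)$. We measure the distance to $\partial\Sigma$ by the comparable function
$$\psi=\Big(\frac1a+\frac1b+\frac1{1-a-b}\Big)^{-1}.$$

\begin{lem}\label{volupper}
The function $\mathcal J$ is upper semicontinuous on $\cC$. For compact $\mathcal K\subset\cC$,
$$\limsup N^{-2}\log\nu_N\big((S/N^2,f_N)\in\mathcal K\big)\le\max_{\mathcal K}\mathcal J.$$
\end{lem}

\begin{proof}
On $\{\psi\ge\eta\}$ we have $|\nabla f|\le Cs/\eta$, so $\mu_f(\psi\ge\eta)\le Cs^2\eta^{-2}$. It follows that $\int w\,d\mu_f$ is continuous on $\cC$ whenever $w/\psi^3$ is continuous and positive on $\bar\Sigma$. The variational formula for relative entropy, applied to the finite measure $\psi^3\mu_f$, gives
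$$\mathcal J(s,f)=\inf_w\Big(-s+\int w\,d\mu_f-\int\log w\Big).$$
This proves semicontinuity.

Write $w_{ab}=w(a/N,b/N)$. The set of $A$ with $\sum w_{ab}A_{ab}\le N^2h$ has volume at most
$$e^{N^2h}\prod w_{ab}^{-1}=\exp\Big(N^2\Big(h-\int\log w+o(1)\Big)\Big).$$
On the support of $\nu_N$, the numbers $m$, $\mathsf r_i$ and $\mathsf c_i$ lie in $[0,S]$, so they contribute a factor of at most $e^{CN\log N}$. This gives the required bound, up to any small error, on a neighborhood of each point. Cover $\mathcal K$ by finitely many of these.
\end{proof}

\begin{lem}\label{vollower}
If $(s,f)\in\cC$ and $f\le\ell$, then $\liminf N^{-2}\log\nu_N(f_N\le\ell)\ge\mathcal J(s,f)$.
\end{lem}

\begin{proof}
Assume $\mathcal J(s,f)>-\infty$. The concave function $f-s(a+b)$ is nonnegative and not zero. So the concave function $\Theta=\min(s,\ell)-s(a+b)$, which is larger, is at least $c\psi$. Fix a small $\tau>0$.

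We first construct a barrier. With $(x_1,x_2,x_3)=(a,b,1-a-b)$, the second derivative of $-\psi$ in a direction $h$ with $\sum h_i=0$ is
$$2\psi^3\sum_{i<l}\frac1{x_ix_l}\Big(\frac{h_i}{x_i}-\frac{h_l}{x_l}\Big)^2\ge c\psi^3|h|^2.$$
Consider the concave hull of the restriction of $\psi$ to $N^{-1}\Z^2$. Its superdifferential at an interior lattice point contains a disk of radius $c\psi^3/N$. By comparison, there is $\kappa>0$ such that areas $A_{ab}\le\kappa\psi^6$, placed at any set of lattice points, give a measure $\mu''$ with $\phi[\mu'']\le\tau\Theta$.

Let $\Sigma'\subset\Sigma$ be a closed triangle, and let $h=(1-5\tau)^2\det\nabla^2f$ on $\Sigma'$ and $h=0$ elsewhere. By comparison, $\phi[h]\le(1-5\tau)\Theta$. Approximating in $L^1$, we find $h'$, continuous and positive on $\Sigma'$ and zero elsewhere, with $\int_{\Sigma'}\log h'\ge\int_{\Sigma'}\log h-\tau$ and $\phi[h']\le(1-4\tau)\Theta$ on $\Sigma'$.

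Give the lattice points of $\Sigma'$ independent exponential areas with means $h'$. The resulting measure $\mu'$ converges weakly to $h'$ in probability. By the law of large numbers, the set of these areas for which $\phi[\mu']\le(1-3\tau)\Theta$ on $\Sigma'$ has volume at least $\exp(N^2\int_{\Sigma'}(1+\log h')-o(N^2))$. The inequality extends to $\Sigma$, because $\phi[\mu']$ is the concave hull of its values on $\Sigma'\cup\partial\Sigma$.

Outside $\Sigma'$, take any areas $A_{ab}\le\kappa\psi^6$. Take all row and column sums in $[sN-1/N,sN]$, so that $f_N\le s(a+b)$ on $\partial\Sigma$. By comparison,
$$f_N\le s(a+b)+\phi[\mu']+\phi[\mu'']\le s(a+b)+(1-2\tau)\Theta\le\ell.$$
Where $a+b=1-1/N$ we have $\Theta\le s/N$, so $m\ge2\tau sN-1\ge1$ for large $N$. The lower limit in the lemma is therefore at least
$$-s+\int_{\Sigma'}(1+\log h)-\tau+\int_{\Sigma\setminus\Sigma'}\log(\kappa\psi^6).$$
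Let $\Sigma'$ increase to $\Sigma$, and then let $\tau\to0$.
\end{proof}

For a symmetric matrix $X\ge-1$, let
$$\Psi(X)=\tr X-\log\det(1+X).$$
This function is convex and nonnegative, and vanishes only at $0$. If $X$ is a matrix-valued measure, then $\int\Psi(X)$ means the integral for the absolutely continuous part plus the trace of the singular part.

\begin{lem}\label{bregman}
Let $(s,f)\in\cC$, and let $X$ be the Hessian of $f_*-f$ in an orthonormal frame for $-\nabla^2f_*$. Then
$$\cR(s,f)\ge\int_\Sigma\Psi(X)\qquad\text{and}\qquad\cR(s,f)\ge s-1-\log s.$$
Moreover, $\cR$ vanishes only at $(1,f_*)$.
\end{lem}

\begin{proof}
Write $a=\sin^2\frac x2$ and $b=\sin^2\frac y2$, so that $f_*=\sin^2\frac{x+y}2$ and $x+y<\pi$. Differentiation gives
$$H:=(-\nabla^2f_*)^{-1}=\frac1{2\sin^2(x+y)}\begin{pmatrix}\sin^3x/\sin y&\sin x\sin y\cos(x+y)\\ \sin x\sin y\cos(x+y)&\sin^3y/\sin x\end{pmatrix},$$
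which is positive definite, and
$$\operatorname{div}H=\frac1{\sin^2(x+y)}\Big(\frac{\sin2x}{\sin y},\frac{\sin2y}{\sin x}\Big)=(\partial_bY,-\partial_aY),\qquad Y=\frac{\cos x\sin y}{\sin(x+y)}.$$
Let $\varphi$ be smooth on $\bar\Sigma$ and zero near the side $a+b=1$. The normal components of $H$ vanish on the other two sides, $Y=0$ on $b=0$, and $Y=1$ on $a=0$. Two integrations by parts give
\begin{equation}\label{delta}
\int\tr(H\nabla^2\varphi)=\int dY\wedge d\varphi=\oint Y\,d\varphi=\varphi(0).
\end{equation}
There is no extra term at the origin, since all the forms involved are bounded in the coordinates $(x,y)$.

Extend the convex function $(s-\eta-f)_+$ by zero to the open quadrant, shift its argument by $(\eta,\eta)$, and mollify. Then \eqref{delta} applies, and $\varphi(0)\le s$. Letting $\eta\to0$ gives $\int\tr(-H\nabla^2f)\le s$. As $\Sigma$ has area $\frac12$, this says that $\int\tr X\le s-1$, which is the first inequality. The second follows from $\cR(s,f)=\cR(1,f/s)+s-1-\log s$.

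If $\cR=0$, then $s=1$ and $f-f_*$ is affine, so $f=f_*+c(1-a-b)$. The bound $f\ge a+b$ near the origin gives $c\ge0$. The bound $f\le1$ near the opposite side, where $\nabla f_*=0$, gives $c\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torusprop}]
Cram\'er's bound for $S$ shows that $(S/N^2,f_N)$ is exponentially tight. By Lemma \ref{bregman}, $\mathcal J$ is maximal at $(1,f_*)$. Lemmas \ref{volupper} and \ref{vollower}, the latter with $\ell=2(a+b)$, then show that $\nu_N$ has total mass $\exp(N^2\mathcal J(1,f_*)+o(N^2))$. Since $\cR=\mathcal J(1,f_*)-\mathcal J$, we get the lower bound in the proposition, and the large deviation upper bound with rate $\cR$ for all closed sets. In particular $f_N\to f_*$.

The event $\{f_N\le\ell\}$ is decreasing in the weights. So is the event that $f_N\le f_*+\eta$ on a given finite set, and its probability tends to $1$. By the Harris inequality, imposing the second event does not change the rate. Let the finite set become dense and let $\eta\to0$. The last claim follows because the sublevel sets of $\cR$ are compact.
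\end{proof}

\section{The limiting problem and computations}

The directed landscape corresponds to a neighborhood of the corner $(0,0)$ of $\Sigma$, in directions close to the diagonal. We use the coordinates
$$\rho=a+b,\qquad j=\frac{a-b}2,\qquad v=\frac j\rho,$$
for which $dj\,d\rho=da\,db$. For a convex Lipschitz function $K:\R\to\R$ and $\delta>0$, let
$$\ell_{K,\delta}=2\rho\big(1-\delta^2K(v/\delta)\big).$$

\begin{pro}\label{limitprop}
As $\delta\to0$, $\ \delta^{-5}\inf\{\cR(s,f):f\le\ell_{K,\delta}\}\to\Phi(K\vee v^2)$.
\end{pro}

The computations are simplest in five dimensions. We regard a function $k(v,\rho)$ as a function of $(y,v)\in\R^4\times\R$ through $\rho=r^2/2$ and $r=|y|$. The measure $dj\,d\rho=\frac12r^3\,dr\,dv$ is then a multiple of Lebesgue measure, and we use this multiple in all integrals. The Hessian of $\rho k$ in the variables $(j,\rho)$ is the quadratic form
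$$(\rho k)_{\rho\rho}\,d\rho^2+2\rho k_{\rho v}\,d\rho\,dv+\rho k_{vv}\,dv^2.$$
For $u_0=\rho k_0$, where $k_0=v^2+\rho/2$, this equals $r^2(dr^2+dv^2)$. So in an orthonormal frame for $\nabla^2u_0$, the Hessian of $\rho k$ is
$$\cH k=\frac12\begin{pmatrix}\Delta_yk&k_{rv}\\k_{rv}&k_{vv}\end{pmatrix}.$$
Since $\tr\cH k=\frac12\Delta k$, every test function satisfies
\begin{equation}\label{five}
\cM(u_0+\rho k)=\int\Psi(\cH k).
\end{equation}
By convexity $k_0+k$ increases with $\rho$, so the constraint in \eqref{phi} just says that $v^2+k(v,0)\ge L(v)$. The rescaling $k\mapsto\delta^2k(\cdot/\delta)$ on $\R^5$ multiplies \eqref{five} by $\delta^5$.

\begin{lem}\label{lipschitz}
The function $\Phi$ is finite, nonnegative and convex. For each $V$, it is bounded and Lipschitz in the uniform norm on the profiles that equal $v^2$ for $|v|\ge V$.
\end{lem}

\begin{proof}
Nonnegativity and convexity follow from \eqref{five}. By rescaling a small bump function we get $k_1\ge0$ with $|\cH k_1|\le\frac12$ and $k_1(v,0)\ge V^2+1$ for $|v|\le V$. The profiles in question satisfy $L-v^2\le V^2$, so $k_1$ is feasible for all of them. If $k$ is feasible for $L$ and $|L'-L|\le\eta\le1$, then $(1-\eta)k+\eta k_1$ is feasible for $L'$. Hence $\Phi(L')\le\Phi(L)+C\eta$.
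\end{proof}

\begin{lem}\label{mollify}
Let $k$ be a bounded function of $(v,\rho)$ on a ball about the origin of $\R^5$. Suppose that, away from the axis $y=0$, $\cH k$ is a measure with $\cH k\ge-1$ and $\int\Psi(\cH k)<\infty$. Then the convolution $\bar k$ of $k$ with a radial mollifier satisfies $\cH\bar k\ge-1$ and $\int\Psi(\cH\bar k)\le\int\Psi(\cH k)$, where the first integral is over the smaller ball on which $\bar k$ is defined.
\end{lem}

\begin{proof}
Since $|X|\le C(1+\Psi(X))$, the measures $\Delta_yk$, $k_{vv}$ and $\nabla_yk_v$ are finite away from the axis. They are the distributional derivatives on the whole ball, because cutting off at distance $h$ from the axis causes an error $O(h^{-2}h^4)$. We have
$$\det(1+\cH k)=\alpha\beta-|\gamma|^2,\qquad(\alpha,\beta,\gamma)=\big(1+\tfrac12\Delta_yk,\ 1+\tfrac12k_{vv},\ \tfrac12\nabla_yk_v\big).$$
(This operator also appears in \cite{Don10}.) The condition $\cH k\ge-1$ says that $(\alpha,\beta,\gamma)$ lies in the Lorentz cone $\{\alpha,\beta\ge0,\ \alpha\beta\ge|\gamma|^2\}$. This cone is convex, and on it $\log(\alpha\beta-|\gamma|^2)$ is concave and increasing for the order that the cone defines. The map $k\mapsto(\alpha,\beta,\gamma)$ commutes with translations of $\R^5$, so Jensen's inequality gives the result.
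\end{proof}

\begin{proof}[Proof of Proposition \ref{limitprop}]
In terms of $u=\rho-f/2$, the constraint is $u/\rho\ge\delta^2K(v/\delta)$. The function $f_*$ becomes $u_*=\rho k_*$, where
$$k_*=\tfrac12+\rho w-\sqrt{w(1-\rho+\rho^2w)},\qquad w=\tfrac14-v^2.$$
This is smooth on $\{|v|\le\frac14,\ 0\le\rho\le1\}$ and increasing in $\rho$, and $k_*(v,0)\ge v^2$. Near the origin,
\begin{equation}\label{taylor}
k_*=k_0+O\big((r^2+v^2)^2\big),\qquad\cH k_*=1+O(r^2+v^2).
\end{equation}

\emph{Upper bound.} Let $\eta>0$, and let $u=u_0+\rho k$ be feasible for $(K+\eta)\vee v^2$. Choose $O=\{|v|,r<V\}$ containing the support of $k$ and so large that $K\le v^2$ for $|v|\ge V$. For small $\tau>0$, put
$$\tilde u=u_*+(1-\tau)\rho\,\delta^2k(\cdot/\delta).$$
For small $\delta$, \eqref{taylor} shows that on $\delta O$ the Hessian of $\tilde u$ is at least $1-\tau$ times the Hessian of the rescaled $u$. So $\tilde u$ is convex, and $\tilde f=2\rho-2\tilde u$ satisfies $(1,\tilde f)\in\cC$. If $\tau\|k\|_\infty<\eta$, then the constraint holds on the closure of $\delta O$, again by \eqref{taylor}. It holds elsewhere because $k_*$ is at least $v^2$ and increases with $\rho$. Finally,
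$$\delta^{-5}\cR(1,\tilde f)\le\cM(u)+|O|\big(C\delta^2-2\log(1-\tau)\big).$$
Let $\delta\to0$ and $\tau\to0$, optimize over $u$, and let $\eta\to0$ using Lemma \ref{lipschitz}.

\emph{Lower bound.} By Proposition \ref{torusprop} and the upper bound, it is enough to consider $(s,f)$ with $f\le\min(\ell_{K,\delta},f_*)$ and $\cR=\cR(s,f)\le C\delta^5$. Write $u=u_*+\rho k$, so that $0\le k\le1$. We will turn $k$ into a test function by mollifying it and cutting it off.

We first estimate $k$. Let $\lambda\in[0,1]$ be the negative part of the least eigenvalue of the absolutely continuous part of the matrix $X$ in Lemma \ref{bregman}. That lemma gives
$$\|\lambda\|_2+|1-s|\le C\delta^{5/2},\qquad\text{and by definition}\qquad\nabla^2(\rho k)\ge-\lambda\nabla^2u_*.$$
The function $\Xi(\rho)=\int_{|v|<1/4}\rho k\,dv$ has $\Xi(0)=0$, $\Xi(1)=(1-s)/4$ and $-\Xi''\le C\int_{|v|<1/4}\lambda\,dv$. The Green's function of $[0,1]$ is bounded by each of its arguments, so
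$$\Xi\le|1-s|+C\iint\lambda\rho\,d\rho\,dv\le C\delta^{5/2}.$$
Thus, on the ball of radius $\frac14$ in $\R^5$, we have $\|k\|_1\le C\delta^{5/2}$ and $-\Delta k\le C\lambda$. The last inequality holds across the axis, as in Lemma \ref{mollify}.

Let $\mathcal P$ be the Newtonian potential of the restriction of $C\lambda$ to this ball. Then $k-\mathcal P$ is subharmonic and at most $k$, so $k\le\mathcal P+C\delta^{5/2}$ on the ball of radius $\frac18$. The Hardy--Littlewood--Sobolev inequality gives $\|\mathcal P\|_{10}\le C\|\lambda\|_2$. Splitting the convolution at distance $\delta$ gives $\mathcal P\le C\delta^2+C\delta^{-1/2}\|\lambda\|_2$. So on the ball of radius $\frac18$,
\begin{equation}\label{kbounds}
\|k\|_{10}\le C\delta^{5/2},\qquad\|k\|_\infty\le C\delta^2.
\end{equation}

Fix $\tau>0$. For small $\delta$ we have $\nabla^2u_0\ge(1-\tau)\nabla^2u_*$ on the ball of radius $5\delta^{1/4}$. By the min-max principle, each eigenvalue of $(1-\tau)\cH k$ lies there between $0$ and the corresponding eigenvalue of $X$. Let $\bar k\ge0$ be the mollification of $(1-\tau)k$ at scale $\tau\delta$. On the ball of radius $4\delta^{1/4}$, Lemmas \ref{bregman} and \ref{mollify} give
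$$\cH\bar k\ge-1,\qquad\int\Psi(\cH\bar k)\le\cR.$$
On this ball $\bar k$ also satisfies \eqref{kbounds}, $|\nabla\bar k|\le C\delta/\tau$ and $\|(-\Delta\bar k)_+\|_2\le C\delta^{5/2}$.

By the pigeonhole principle, there is $R\in[\delta^{1/2},\delta^{1/4}]$ such that $\|\bar k\|_{10}=o(\delta^{5/2})$ on the shell with radii $R/2$ and $4R$. By H\"older's inequality, $\|\bar k\|_2=o(R^2\delta^{5/2})$ there. Since $\bar k\ge0$, Caccioppoli's inequality bounds the integral of $|\nabla\bar k|^2$ over the shell with radii $R$ and $2R$ by
$$C\|\bar k\|_2\,\|(-\Delta\bar k)_+\|_2+CR^{-2}\|\bar k\|_2^2=o(R^2\delta^5),$$
where the norms are taken on the larger shell.

Let $\chi$ be a smooth radial cutoff at scale $R$, equal to $1$ up to radius $R$ and to $0$ beyond $2R$. The matrix $E=\cH(\chi\bar k)-\chi\cH\bar k$ is supported on the smaller shell, and $|E|\le C(|\nabla\bar k|/R+\bar k/R^2)$. Hence $\|E\|_\infty\to0$ and $\|E\|_2^2=o(\delta^5)$. Put $\hat k=(1-\tau)\chi\bar k$, so that
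$$\cH\hat k=(1-\tau)\,\chi\cH\bar k+\tau\cdot\tfrac{1-\tau}\tau E.$$
For small $\delta$ we get $\cH\hat k>-1$, and convexity of $\Psi$ gives $\int\Psi(\cH\hat k)\le\cR+o(\delta^5)$.

The nonnegative function $\delta^{-2}\hat k(\delta\,\cdot)$ therefore defines a test function with energy at most $\delta^{-5}\cR+o(1)$. By the constraint on $u$ and \eqref{taylor}, we have $\delta^{-2}k(\delta\,\cdot)\ge K-k_0-O(\delta^2)$ on bounded sets. As $K\le v^2$ for large $|v|$, the test function is feasible for $(K-C\tau)\vee v^2$. Let $\delta\to0$, and then let $\tau\to0$ using Lemma \ref{lipschitz}.
\end{proof}

\section{Proofs of main theorems}

It remains to pass from the torus to the landscape. We first list the facts that we need. By \cite{DOV}, the law of $\Le$ is translation invariant, every pair of points is joined by a geodesic, and $\Le\to d$ in probability uniformly on bounded sets. Also, $(\Le-d)(x,s;y,t)$ is $\e(t-s)^{1/3}$ times a GUE Tracy--Widom variable. So by \cite{RRV},
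\begin{equation}\label{TW}
P\big((\Le-d)(x,s;y,t)<-h\big)\le C\exp\Big(-\frac{ch^3}{\e^3(t-s)}\Big).
\end{equation}

Put independent exponential weights on $\Z^2$, and place the site $(i_1,i_2)$ at the space-time point
$$\e^{3/2}\big(\delta^2(i_1-i_2)/2,\ \delta^3(i_1+i_2)\big).$$
There are then $\e^{-3}\delta^{-5}$ sites per unit area. If an up-right path has $n$ steps and weight $w$, not counting its first site, we call $\e^{3/2}\delta(w-2n)/2$ its \emph{length}. Let $G(z;z')$ be the largest length of a path from $z$ to $z'$, with points rounded to sites. By \citet[Theorem 1.7]{DV} and the scale invariance of $\mathcal L$, we have $G\to\Le$ in law as $\delta\to0$, uniformly on compact subsets of $\R^4_\uparrow$, and first moments converge.

Events that bound passage times from above are positively correlated, by the Harris inequality. Passage times are convex functions of weights that have a log-concave density, so their joint distribution functions are log-concave by Pr\'ekopa's theorem. Both properties pass to $\Le$.

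In these units, $f_N\le\ell_{K,\delta}$ is the event $\mathcal T(K)$ that every cycle on the torus with displacement $(x,t)$ has length at most $-tK(x/t)$. Propositions \ref{torusprop} and \ref{limitprop} say that
\begin{equation}\label{torusrate}
\lim_{\delta\to0}\lim_{N\to\infty}\delta^{-5}N^{-2}\log P(\mathcal T(K))=-\Phi(K\vee v^2).
\end{equation}

We need three lemmas. The first turns bounds on means into bounds on probabilities. We write $H_{\mathcal G}$ for relative entropy on a $\sigma$-field $\mathcal G$.

\begin{lem}\label{jensen}
Let $X\le Y$ be random vectors in $\R^n$, with $X$ measurable for $\mathcal G$ and $x\mapsto P(X\le x)$ log-concave. Let $Q$ be a probability measure with $E_QY\le y$, and suppose that all $|y_i|$ and $E_Q(Y_i)_+$ are at most $C$. Then for $\eta>0$,
$$-\log P(X\le y+\eta)\le H_{\mathcal G}(Q|P)+C'(n,\eta,C).$$
\end{lem}

\begin{proof}
Choose constants $c_i$ with $E_Q(Y_i\vee c_i)=y_i+\eta/2$, and let $Y_i'$ be $Y_i\vee c_i$ rounded up to $\frac\eta2\Z$. Then $E_QY'\le y+\eta$. The means $E_Q|Y_i'|$ are bounded in terms of $C$ and $\eta$, so the Shannon entropy of $Y'$ under $Q$ is at most some $C'$. Let $Q_x=Q(\cdot\,|Y'=x)$. This measure is supported on $\{X\le x\}$ and is at most $Q/Q(Y'=x)$. Therefore
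$$-\sum_xQ(Y'=x)\log P(X\le x)\le\sum_xQ(Y'=x)H_{\mathcal G}(Q_x|P)\le H_{\mathcal G}(Q|P)+C'.$$
Apply Jensen's inequality on the left.
\end{proof}

\begin{lem}\label{net}
Let $Z\subset\R^4_\uparrow$ be a compact set involving finitely many times, and let $e$ be continuous on a neighborhood $O$ of $Z$. Suppose that, along a sequence $\e\to0$,
$$\liminf\e^3\log P(\Le\le e+\eta\text{ on }Z')\ge-\beta$$
for every finite $Z'\subset O$ and every $\eta>0$. Then the same is true for $Z'=Z$.
\end{lem}

\begin{proof}
Let $h$ be small. For $(z;z')\in Z$, define $z_n$ by rounding the position of $z$ down to $h2^{-n}\Z$ and decreasing its time by $h2^{-n}$. Define $z_n'$ in the same way, but increasing the time. The pairs $(z_0;z_0')$ form a finite subset of $O$, and $e(z_0;z_0')\le e(z;z')+\eta$. By the triangle inequality and continuity,
$$\Le(z;z')\le\Le(z_0;z_0')-\sum_{n\ge0}\big(\Le(z_n;z_{n+1})+\Le(z_{n+1}';z_n')\big).$$
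At most $C2^n/h$ different pairs occur at level $n$. By \eqref{TW}, each of them has distance at least $-h2^{-n}-\eta2^{-n/6}$, except with probability $C\exp(-c\eta^32^{n/2}h^{-1}\e^{-3})$. For small $h$, the total exceptional probability is $O(\exp(-(\beta+1)\e^{-3}))$. Outside the exceptional event, the bound on the finite set gives $\Le\le e+C\eta$ on $Z$.
\end{proof}

\begin{lem}\label{steep}
Fix $M,\kappa>0$ and a bounded set $B\subset\R^2$. Let $\mathcal S(B)$ be the event that every path with endpoints in $B$ and displacement $(x,t)$ has length at most $-2M|x|+M^2t+\kappa$. Then $\lim_{\e\to0}\liminf_{\delta\to0}P(\mathcal S(B))=1$.
\end{lem}

\begin{proof}
Let $h=\kappa/(2M^2)$ and $z''=z'+(0,h)$. Then $G(z;z')\le G(z;z'')-G(z';z'')$. Both pairs on the right stay in a compact subset of $\R^4_\uparrow$. So in the double limit, the right side converges uniformly to $-x^2/(t+h)$, which is at most $-2M|x|+M^2(t+h)$.
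\end{proof}

Now fix a Lagrangian $L$. Choose $V\ge1$ and a square $D$ with integer corners such that $L-v^2$ is supported in the interior of $D\times[-V,V]$, and put $M=10V$. For $\kappa$ a negative power of $2$, let $Z_\kappa$ be the set of pairs $(z;z+\kappa(v,1))$ such that $z\in D$, the time of $z$ is in $\kappa\Z$, and $|v|\le M$. Define
$$E_{\kappa,\eta}=\big\{\Le(z;z+\kappa(v,1))\le-\kappa(L(z,v)-\eta)\text{ on }Z_\kappa\big\}.$$

\begin{pro}\label{local}
There is $C$, depending on $L$, such that for each $\eta\in(0,1)$ and all sufficiently small $\kappa$,
$$\limsup_{\e\to0}\big|\e^3\log P(E_{\kappa,\eta})+I(L)\big|\le C\eta.$$
\end{pro}

\begin{proof}
Cut $D$ into dyadic squares $B$, on each of which $L(z,\cdot)$ is within $\eta/2$ of its value $L_B$ at the center. By Lemma \ref{lipschitz}, $\sum|B|\Phi(L_B)=I(L)+O(\eta)$. Let $K_B$ equal $L_B$ on $[-V,V]$ and $2V|v|-V^2$ elsewhere. Then $K_B$ is convex and Lipschitz, $K_B\vee v^2=L_B$, and $K_B\le V^2+2V|v|$. Write $B^+$ for the square obtained by adding a margin $\sqrt\kappa$ to $B$. We let $\delta\to0$ along values for which time $\kappa$ is an even number of lattice steps.

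\emph{Upper bound on the probability.} In the interior of each $B$, choose a square $B'$ with dyadic corners and $|B'|\ge(1-\eta)|B|$. Put $K=K_B-2\eta$. A \emph{piece} is a lattice path between two consecutive times of $\kappa\Z$. It is \emph{tame} if its position stays within $M\kappa$ of its initial position, and \emph{good} if its length is at most $-\kappa K(v)$, where $v$ is its mean velocity.

Let $\mathcal G_B$ be the event that all tame pieces starting in $B'$ are good. For small $\kappa$ these events depend on disjoint sets of weights. Since $G\to\Le$ and we have left a margin of $\eta\kappa/2$,
\begin{equation}\label{product}
P(E_{\kappa,\eta})\le\liminf_{\delta\to0}\prod_BP(\mathcal G_B).
\end{equation}

Let $N$ be a large multiple of the height of $B'$ in lattice steps. Cover the torus by $n=(1+o(1))N^2\e^3\delta^5/|B'|$ lattice translates of $B'$, with time shifts in $\kappa\Z$. Here $o(1)$ refers to $N\to\infty$ and then $\delta\to0$. Suppose that all the corresponding translates of $\mathcal G_B\cap\mathcal S(B'^+)$ occur.

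We claim that every piece is then good. Cut a piece that is not tame each time it has moved by $M\kappa$ since the last cut. There are $l\ge1$ cuts, so its length is at most
$$-2M^2\kappa l+M^2\kappa+(l+1)\kappa\le-98V^2l\kappa.$$
Its mean velocity satisfies $|v|\le3lM$, so $K(v)\le61V^2l$, which proves the claim. Summing over the pieces of a cycle and using the convexity of $K$, we see that $\mathcal T(K)$ occurs.

By the Harris inequality and Lemma \ref{steep}, $P(\mathcal T(K))\ge(P(\mathcal G_B)/2)^n$ for small $\e$ and $\delta$. Now \eqref{torusrate} gives
$$\limsup_{\delta\to0}\e^3\log\big(P(\mathcal G_B)/2\big)\le-|B'|\,\Phi(K\vee v^2).$$
Together with \eqref{product} and Lemma \ref{lipschitz}, this is the upper bound.

\emph{Lower bound on the probability.} Fix $B$, and let $e(z;z')=-tK_B(x/t)$ when $z'-z=(x,t)$. Let $Q$ be the law of the weights on the torus conditioned on $\mathcal T(K_B)$, and extend the weights periodically. This law is translation invariant.

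For an up-right lattice vector $\mathbf i$, concatenate optimal paths from $l\mathbf i$ to $(l+1)\mathbf i$ for $0\le l<N$. This gives a closed walk on the torus, which splits into cycles. By the convexity of $K_B$, its length is at most $Ne(0;\mathbf i)$. Taking expectations gives $E_QG\le e$ for all ordered pairs of sites. By the Harris inequality we also have $E_QG_+\le EG_+$.

Relative entropy with respect to a product measure is superadditive over disjoint sets of sites. Pack the torus with translates of $B^+$ and use \eqref{torusrate}. For the $\sigma$-field $\mathcal G$ of the weights in $B^+$, this gives
$$H_{\mathcal G}(Q|P)\le\e^{-3}|B^+|\big(\Phi(L_B)+o(1)\big).$$

Let $Z$ be the set of pairs in $Z_\kappa$ that start in $B$, and let $Z'$ be a finite subset of a small neighborhood of $Z$. Let $Y$ be the vector of passage times for the pairs in $Z'$, and let $X$ be the same vector with paths restricted to $B^+$. For any $\eta'>0$, Lemma \ref{jensen} gives
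$$-\log P(X\le e+\eta')\le\e^{-3}|B^+|\big(\Phi(L_B)+o(1)\big)+C',$$
where $C'$ does not depend on $\e$.

Consider a path for one of these pairs that leaves $B^+$. By cutting it at its first exit, we see that on $\mathcal S(B^+)$ its length is at most $-M\sqrt\kappa$. For small $\kappa$ this is less than $e$, which is $O(\kappa)$. So by the Harris inequality and Lemma \ref{steep}, we can replace $X$ by $Y$ at the cost of a factor $2$. Let $\delta\to0$ and apply Lemma \ref{net} to get
$$\liminf_{\e\to0}\e^3\log P(\Le\le e+\eta\kappa/2\text{ on }Z)\ge-|B^+|\,\Phi(L_B).$$

Intersect these events over all $B$, and also with $\{\Le\le d+\eta\kappa/2\text{ on }Z_\kappa\}$, whose probability tends to $1$. The intersection is contained in $E_{\kappa,\eta}$. Positive correlation gives the lower bound, since $|B^+|\to|B|$ as $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metricthm}]
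Take $n$ so large that $U$ contains every $Z_\kappa$. For a pair in $Z_\kappa$, a path that does at least as well for $L$ as the straight line has $\int\gamma'^2\le C\kappa$, and so stays within $C\kappa$ of its starting point. By uniform continuity and Jensen's inequality,
$$e_L(z;z+\kappa(v,1))\le-\kappa\big(L(z,v)-\eta/2\big)$$
for small $\kappa$. Thus $\{\Le\le e_L+\eta\kappa/2\text{ on }U\}\subset E_{\kappa,\eta}$, and Proposition \ref{local} gives the upper bound.

For the lower bound, intersect $E_{\kappa,\eta}$ with the event that $\Le\le d+\eta\kappa$ for all pairs of points in $[-n',n']\times[-n,n]$. By positive correlation this does not change the rate. Let $(p;q)\in U$. Since $e_L\ge d-C$ on $U$, we can choose $n'$ so large that $\Le(p;q)\le e_L(p;q)$ whenever a geodesic from $p$ to $q$ reaches $\pm n'$.

Otherwise, cut the geodesic at the times in $\kappa\Z$, and compare the length of each part with $-\int L$ along its chord. For a pair in $Z_\kappa$ the excess is at most $2\eta\kappa$. For any other part of duration $\kappa$ we have $L=v^2$ along the chord, so the excess is at most $\eta\kappa$. The two end parts have excess at most $C\kappa$. Hence $\Le\le e_L+C(\eta+\kappa)$ on $U$, and Proposition \ref{local} gives the lower bound.
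\end{proof}

\begin{proof}[Proof of Theorem \ref{pointthm}]
There is a Lagrangian $L_1$ with $e_{L_1}(p_i;q_i)\le\alpha_i-1$ for all $i$: take $v^2\vee\chi(z)$ for a sufficiently high and wide bump function $\chi$. Both $e_L$ and $I(L)$ are convex in $L$. Taking convex combinations with $L_1$, we see that the infimum in the theorem is finite, and that it changes continuously when all the $\alpha_i$ are shifted by a small constant. The lower bound on the probability now follows from Theorem \ref{metricthm}.

For the upper bound, let $\mathcal A$ be the event in the theorem. Take a sequence $\e\to0$ along which $-\e^3\log P(\mathcal A)$ tends to its lower limit $\beta<\infty$. We will construct a nearly feasible Lagrangian with rate at most $\beta$.

Let $\bar e=E[\Le\,|\,\mathcal A]$. It satisfies the reverse triangle inequality, and $\bar e(p_i;q_i)\le\alpha_i$. By \eqref{TW} and positive correlation,
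\begin{equation}\label{meanbounds}
-C(t-s)^{1/3}\le(\bar e-d)(x,s;y,t)\le C\e(t-s)^{1/3}.
\end{equation}
Let $s_i$ and $t_i$ be the times of $p_i$ and $q_i$. Choose $n'$ so that every path from $p_i$ to $q_i$ that leaves $[-n',n']$ has $-\int\gamma'^2\le\alpha_i$. Fix a small $\tau>0$, and then a mollifier $\varphi$ on $\R^2$ with sufficiently small support. On the strip $s_i+\tau/2<t<t_i-\tau/2$, the functions
$$z\mapsto\int\varphi(w)\,\bar e(p_i;z+w)\,dw$$
have locally bounded derivatives of all orders, uniformly in $\e$. Along a subsequence they converge to smooth functions $h_i$. Let $\chi_i:\R^2\to[0,1]$ be continuous, compactly supported in the strip, and equal to $1$ on $[-n',n']\times[s_i+\tau,t_i-\tau]$. Define the Lagrangian
$$L(z,v)=v^2+\max_i\chi_i(z)\big(-\partial_th_i(z)-v\,\partial_xh_i(z)-v^2\big)_+.$$

We first show that $I(L)\le\beta$. Let $Q$ be the law of $\Le$ conditioned on $\mathcal A$ and then translated by an independent vector with density $\varphi$. Its density with respect to $P$ is at most $1/P(\mathcal A)$. By \eqref{meanbounds}, $E_Q\Le\le d+o(1)$. By the triangle inequality, $E_Q\Le(z;z')\le h_i(z')-h_i(z)+o(1)$ in the $i$th strip. So for small $\kappa$ and $\e$,
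$$E_Q\Le(z;z+t(v,1))\le-t\big(L(z,v)-\eta/2\big)$$
on a neighborhood of $Z_\kappa$. The means of the positive parts are bounded, by positive correlation. Lemma \ref{jensen} with $X=Y$, followed by Lemma \ref{net}, gives $\liminf\e^3\log P(E_{\kappa,\eta})\ge-\beta$ along our sequence. By Proposition \ref{local}, $I(L)\le\beta+C\eta$ for every $\eta$.

Next consider a path from $p_i$ to $q_i$ that stays in $[-n',n']$. Let $z$ and $z'$ be its points at times $s_i+\tau$ and $t_i-\tau$. Along this path,
$$-\int L\le d(p_i;z)+h_i(z')-h_i(z)+d(z';q_i).$$
By \eqref{meanbounds}, $h_i(z)\ge d(p_i;z)-C\tau^{1/3}$. By \eqref{meanbounds} and the triangle inequality, $h_i(z')\le\alpha_i-d(z';q_i)+C\tau^{1/3}$. Hence $e_L(p_i;q_i)\le\alpha_i+C\tau^{1/3}$ for all $i$, with $C$ independent of $\tau$. Letting $\tau\to0$ shows that the infimum is at most $\beta$.
\end{proof}

\begin{thebibliography}{99}

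\bibitem[Abreu(1998)]{Abreu} Abreu, M. (1998). K\"ahler geometry of toric varieties and extremal metrics. \emph{Internat. J. Math.} 9.

\bibitem[Basu et al.(2021)]{BGS} Basu, R., Ganguly, S. and Sly, A. (2021). Upper tail large deviations in first passage percolation. \emph{Comm. Pure Appl. Math.} 74.

\bibitem[Berggren and Borodin(2024)]{BB} Berggren, T. and Borodin, A. (2024). Crystallization of the Aztec diamond. arXiv:2410.04187.

\bibitem[Das et al.(2024)Das, Dauvergne and Vir\'ag]{DDV} Das, S., Dauvergne, D. and Vir\'ag, B. (2024). Upper tail large deviations of the directed landscape. arXiv:2405.14924.

\bibitem[Dauvergne et al.(2022)]{DOV} Dauvergne, D., Ortmann, J. and Vir\'ag, B. (2022). The directed landscape. \emph{Acta Math.} 229.

\bibitem[Dauvergne and Vir\'ag(2021)]{DV} Dauvergne, D. and Vir\'ag, B. (2021). The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

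\bibitem[de Gier et al.(2021)]{dGKW} de Gier, J., Kenyon, R. and Watson, S. (2021). Limit shapes for the asymmetric five vertex model. \emph{Comm. Math. Phys.} 385.

\bibitem[Derrida and Appert(1999)]{DA} Derrida, B. and Appert, C. (1999). Universal large-deviation function of the Kardar--Parisi--Zhang equation in one dimension. \emph{J. Stat. Phys.} 94.

\bibitem[Deuschel and Zeitouni(1999)]{DZ} Deuschel, J.-D. and Zeitouni, O. (1999). On increasing subsequences of i.i.d.\ samples. \emph{Combin. Probab. Comput.} 8.

\bibitem[Donaldson(2002)]{Don02} Donaldson, S. K. (2002). Scalar curvature and stability of toric varieties. \emph{J. Differential Geom.} 62.

\bibitem[Donaldson(2010)]{Don10} Donaldson, S. K. (2010). Nahm's equations and free-boundary problems. In \emph{The Many Facets of Geometry}, Oxford University Press.

\bibitem[Figalli(2017)]{Figalli} Figalli, A. (2017). \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society.

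\bibitem[George and Inchiostro(2022)]{GI} George, T. and Inchiostro, G. (2022). Dimers and Beauville integrable systems. arXiv:2207.09528.

\bibitem[Goncharov and Kenyon(2013)]{GK} Goncharov, A. B. and Kenyon, R. (2013). Dimers and cluster integrable systems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46.

\bibitem[Inoue and Takenawa(2008)]{IT} Inoue, R. and Takenawa, T. (2008). Tropical spectral curves and integrable cellular automata. \emph{Int. Math. Res. Not.}

\bibitem[Johansson(2000)]{Joh} Johansson, K. (2000). Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209.

\bibitem[Kenyon and Okounkov(2006)]{KO} Kenyon, R. and Okounkov, A. (2006). Planar dimers and Harnack curves. \emph{Duke Math. J.} 131.

\bibitem[Kenyon et al.(2006)]{KOS} Kenyon, R., Okounkov, A. and Sheffield, S. (2006). Dimers and amoebae. \emph{Ann. of Math.} 163.

\bibitem[Narayanan and Sheffield(2024)]{NS} Narayanan, H. and Sheffield, S. (2024). Large deviations for random hives and the spectrum of the sum of two random matrices. \emph{Ann. Probab.} 52.

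\bibitem[Olla and Tsai(2019)]{OT} Olla, S. and Tsai, L.-C. (2019). Exceedingly large deviations of the totally asymmetric exclusion process. \emph{Electron. J. Probab.} 24.

\bibitem[Ram\'irez et al.(2011)]{RRV} Ram\'irez, J., Rider, B. and Vir\'ag, B. (2011). Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24.

\bibitem[Spivak(2025)]{Spivak} Spivak, D. (2025). One-point large deviations of the directed landscape geodesic. arXiv:2503.09486.

\bibitem[Verges(2024)]{Verges} Verges, J. (2024). Large deviation principle at speed $n^d$ for the random metric in first-passage percolation. arXiv:2404.09589.

\end{thebibliography}

\end{document}
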